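\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assum}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\K}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Large deviations for the spectral gap of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a uniform random $d$-regular graph on $N$ vertices, where $d\to\infty$ and
$d=o(N)$. We prove large deviation principles for its second and its smallest
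eigenvalue on the scale $\sqrt d$. The speed is $d\log(N/d)$. For
$x=\theta+1/\theta$ with $\theta>1$, the events $\lambda_2\ge x\sqrt d$ and
$\lambda_N\le -x\sqrt d$ have respective costs $\theta^2/2$ and $\theta^2$, so both
rate functions jump at the typical value. Conditionally on the first event, the
second eigenvector is partially localized, and we compute its localized mass.
\end{abstract}

\section{Introduction}

Let $G$ be uniformly distributed among the simple $d$-regular graphs on $N$
vertices, and let $d=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_N$ be the eigenvalues of
its adjacency matrix $A$. For fixed $d$, Friedman \cite{Fr} proved Alon's conjecture
that $\max(\lambda_2,-\lambda_N)\le2\sqrt{d-1}+o(1)$ with high probability. Another
proof is in \cite{Bo}, and the fluctuations were found in \cite{HMY}. For growing
$d$, bounds of order $\sqrt d$ were obtained in \cite{CGJ,TY} by the method of Kahn
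and Szemer\'edi \cite{FKS}, and the sharp constant was established in various
ranges in \cite{BHKY,Sa,He}. A random regular graph is thus a nearly optimal
expander. How unlikely is it to miss the optimal bound by a constant factor?

When $d$ is fixed, this probability is a negative power of $N$, governed by small
dense subgraphs which Friedman called tangles. In the permutation model, the
exponent at each level was computed in \cite{CGTV}. When $d$ grows, the results
above give upper bounds, but to our knowledge even the order of the logarithm of
the probability was unknown. More is known for Erd\H os--R\'enyi graphs. Deviations
of $\lambda_2$ proportional to the mean degree are studied in \cite{BG}. On the
scale of the bulk, the closest result to ours is that of Augeri and Basak
\cite{AB}. For sparse Wigner matrices with mean degree $d\gg\log N$, they obtain a
large deviation principle with speed $d$ and a discontinuous rate function. It does
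not transfer to regular graphs. Regularity is an event of probability about
$d^{-N/2}$, and it excludes the vertices of high degree which produce deviations at
speed $d$.

For dense matrices with independent entries, Guionnet and Husson \cite{GH}
introduced a tilt by spherical integrals. Augeri, Guionnet and Husson \cite{AGH}
discovered that the annealed spherical integral should be analyzed by sorting the
coordinates of the vector according to their size. Small coordinates only feel the
variance of the entries, whereas large ones feel their optimal sub-Gaussian
constant. This was developed into full large deviation principles in \cite{CDG},
which covers centered dense Erd\H os--R\'enyi graphs; see \cite{GHR} for a recent
extension to polynomials in Gaussian matrices. In this article we use the idea of
\cite{AGH} to answer the question above for all degrees $1\ll d\ll N$. For $x\ge2$,
let
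$$\theta(x)=\tfrac12\big(x+\sqrt{x^2-4}\big),\qquad\text{so that}\quad
x=\theta(x)+1/\theta(x).$$

\begin{theorem}\label{main}
Assume that $d\to\infty$ and $d/N\to0$. For every $x>2$,
$$\lim_{N\to\infty}\frac{\log\Pp(\lambda_2\ge x\sqrt d)}{d\log(N/d)}=-\frac{\theta(x)^2}2,
\qquad
\lim_{N\to\infty}\frac{\log\Pp(\lambda_N\le-x\sqrt d)}{d\log(N/d)}=-\theta(x)^2.$$
Moreover, $\lambda_2/\sqrt d$ and $-\lambda_N/\sqrt d$ satisfy large deviation
principles with speed $d\log(N/d)$ and good rate functions $\mathcal I$ and
$2\mathcal I$ respectively, where $\mathcal I=+\infty$ on $(-\infty,2)$,
$\mathcal I(2)=0$, and $\mathcal I(x)=\theta(x)^2/2$ for $x>2$.
\end{theorem}

In particular, the bound $\max(\lambda_2,-\lambda_N)<(2+\eps)\sqrt d$ fails with
probability $(d/N)^{(1/2+o(1))d}$, where the error vanishes when $N\to\infty$ and
then $\eps\to0$. The two rates are achieved by a clique on $\theta\sqrt d$ vertices
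and by a complete bipartite graph with parts of size $\theta\sqrt d$. Passing to the
complement graph gives the case $1\ll N-d\ll N$, with the two rate functions
exchanged. We do not treat fixed $d$, nor $d$ and $N-d$ both proportional to $N$.

The link with \cite{AGH} can be read from the formula. For a Wigner matrix whose
entries have sub-Gaussian constant $K$, the cost of a very large eigenvalue $x$ is
found there to be $Nx^2/4K$. A standardized Bernoulli variable of small parameter
$p\approx d/N$ has $K\sim1/(2p\log(1/p))$, and $N\theta^2/4K$ is then our exponent
for $\lambda_2$. Since it is $o(N)$, the localized mechanism now prevails at every
level $x>2$. Three new difficulties appear. The entries are dependent. The speed is
smaller than the $o(N)$ error in the asymptotics of spherical integrals. Finally, an
eigenvector of a sparse graph can live on many scales between the localized and the
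delocalized ones.

\subsection{Assumptions and notation}
The following is in force throughout.

\begin{assum}
The degree $d=d(N)$ satisfies $d\to\infty$ and $d/N\to0$, and $dN$ is even.
\end{assum}

We set $p=d/(N-1)$, $\ell=\log(1/p)$ and $s_N=d\ell\sim d\log(N/d)$. Then
\begin{equation}\label{speed}
s_N=o(N),\qquad d^{2/3}\log N=o(s_N).
\end{equation}
An event holds \emph{overwhelmingly} if the probability of its complement is at most
$e^{-Ks_N}$ for every fixed $K$ and $N$ large. Positive constants $c,C$ may depend
on the fixed parameters of a statement. We write $|\cdot|$ for the Euclidean norm,
$v_S$ for the vector obtained from $v$ by erasing the coordinates outside $S$, and
$\sigma$ for the semicircle law on $[-2,2]$.

Let $X_{ij}=(A_{ij}-p)/\sqrt d$ for $i\ne j$, and $X_{ii}=0$. For a $d$-regular graph,
\begin{equation}\label{basic}
X\one=0,\qquad X=\frac{A+p\,\mathrm{Id}}{\sqrt d}\ \text{ on }\one^\perp,\qquad
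\|X\|\le2\sqrt d,\qquad \sum_jX_{ij}^2\le1 .
\end{equation}
It is therefore enough to study $\lambda_{\max}(\pm X)$.

We denote by $\Pp$ the law of $G$, and by $\bP$ the Erd\H os--R\'enyi law with
parameter $p$. Thus $\Pp=\bP(\,\cdot\mid\Reg)$, where $\Reg$ is the event of being
$d$-regular. Under $\bP$, the entries of $X$ are centered, bounded by $d^{-1/2}$,
and of variance at most $1/N$. For a Bernoulli variable $\xi$ of parameter $p$, let
$\Lambda(z)=\log\bE e^{z(\xi-p)}$. We say that a quantity is \emph{determined by}
$S$ if it is a function of the edges which meet $S$.

The two laws are compared through the next three lemmas, proved in the appendix.

\begin{lemma}\label{transfer}
We have $\bP(\Reg)=(2\pi d)^{-N/2}e^{o(N)}$. For $N$ large, if $|S|\le N/4$ and the
event $E$ is determined by $S$, then $\Pp(E)\le d^{|S|}\,\bP(E)$.
\end{lemma}

\begin{lemma}\label{local}
Consider a graph on at least $N-Nd^{-1/6}$ and at most $N$ vertices, with
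independent edges whose probabilities are uniformly $(1+o(1))p$. Every degree
sequence has probability at most $(2\pi d)^{-N/2}e^{o(N)}$.
\end{lemma}

\begin{lemma}\label{esd}
Let $\hat\mu_X$ be the empirical spectral measure of $X$. For every weak
neighborhood $\mathcal U$ of $\sigma$, $\Pp(\hat\mu_X\notin\mathcal U)\le e^{-N}$
for $N$ large.
\end{lemma}

\subsection{Statement of the results and scheme of the proof}
The localized mass of a unit vector $v$ is
$$\rho(v)=\sum_iv_i^2\,\one_{\{|v_i|>d^{-1/3}\}}.$$
It is carried by at most $d^{2/3}$ coordinates. For $\beta>1$, define
$$\Gamma^\pm_\beta=\max_{1\le|S|\le d^{2/3}}\ \max_{u\in\R^S,\ |u|=1}
\Big\{\pm\ip u{Xu}+\frac1\beta\big(|(Xu)_{S^c}|^2-1\big)\Big\}.$$
The first term detects dense subgraphs on $S$, and the second one detects vertices
of $S$ with many common neighbors. The main step shows that nothing else can create
an outlier.

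\begin{proposition}\label{reduction}
Let $\beta>1$ and $\eps>0$. Overwhelmingly, for both signs and all unit vectors $v$,
$$\pm\ip v{Xv}\le\beta+\frac1\beta+\rho(v)\,(\Gamma_\beta^\pm-\beta)+\eps .$$
\end{proposition}

The delocalized coordinates of $v$ are removed by a spherical integral. Its $o(N)$
errors are harmless, because we only ask it to show that a certain event has
probability $e^{-cN}$. The intermediate scales are then removed one at a time. What
remains has negligible entropy, and an annealed computation gives its exact cost.

\begin{proposition}\label{localized}
For $\beta>1$ and $a>0$,
$$\limsup_{N\to\infty}\frac1{s_N}\log\Pp(\Gamma^+_\beta\ge a)\le-\beta a+\frac{\beta^2}2,
\qquad
\limsup_{N\to\infty}\frac1{s_N}\log\Pp(\Gamma^-_\beta\ge\beta)\le-\beta^2 .$$
\end{proposition}

Put $\kappa_+=1/2$ and $\kappa_-=1$. Given $x>2$, take $1<\beta<\theta(x)$ and
$\eps<x-\beta-1/\beta$. On the event of Proposition \ref{reduction},
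$\lambda_{\max}(\pm X)\ge x$ forces $\Gamma^\pm_\beta>\beta$. Applying Proposition
\ref{localized} and letting $\beta\uparrow\theta(x)$, we obtain
\begin{equation}\label{upper}
\limsup_{N\to\infty}\frac1{s_N}\log\Pp\big(\lambda_{\max}(\pm X)\ge x\big)\le-\kappa_\pm\theta(x)^2.
\end{equation}
The converse is proved by planting a subgraph.

\begin{proposition}\label{lower}
For $x>2$,
$\displaystyle\liminf_{N\to\infty}\frac1{s_N}\log\Pp\big(\lambda_{\max}(\pm X)\ge x\big)
\ge-\kappa_\pm\theta(x)^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The two limits follow from \eqref{basic}, \eqref{upper}, Proposition \ref{lower} and
the continuity of $\theta$. By Lemma \ref{esd}, for every $\eps>0$, both
$\lambda_2/\sqrt d$ and $-\lambda_N/\sqrt d$ exceed $2-\eps$ overwhelmingly.
Together with \eqref{upper}, this shows that they converge to $2$ in probability.
On $(2,\infty)$ the function $\mathcal I$ is continuous, strictly increasing and
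unbounded. Hence the tail asymptotics give exponential tightness and, by
subtraction, the asymptotics of every interval in $(2,\infty)$. The large deviation
principles follow.
\end{proof}

\subsection*{Organization of the paper}
Section \ref{seclower} proves Proposition \ref{lower}. Section \ref{secsph} studies
the spherical integral over delocalized vectors, and Section \ref{secscales} deduces
Proposition \ref{reduction}. Proposition \ref{localized} is proved in Section
\ref{secloc}. The conditioned eigenvector is described in Section \ref{secvec}. The
appendix contains the proofs of Lemmas \ref{transfer}--\ref{esd}.

\section{The large deviation lower bound}\label{seclower}

We plant a subgraph by the classical switching operation. It acts as a perturbation
of finite rank, which creates an outlier as in the transition of \cite{BBP}.

\begin{proof}[Proof of Proposition \ref{lower}]
Fix a sign and $\beta>\theta=\theta(x)$. Choose $\delta>0$ such that
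$1/\theta-2\delta>1/\beta$, and set $k=\lceil\beta\sqrt d\rceil$. Call a regular
graph \emph{good} if $\|X\|\le(2+x)/2$ and $R=(x\mp X)^{-1}$ satisfies
$|N^{-1}\tr R-1/\theta|\le\delta$. Since $\int(x-t)^{-1}d\sigma(t)=1/\theta$, Lemma
\ref{esd} and \eqref{upper} show that $G$ is good with probability tending to one.
Fix a good graph $G_0$, with associated matrices $A_0$, $X_0$ and $R$.

\emph{Step 1: the location.} For the sign $+$, let $T$ be the adjacency matrix of the
complete graph on a set $S$ of size $k$, and put $u=\one_S/\sqrt k$, $u'=0$. For the
sign $-$, let $T$ be that of the complete bipartite graph between disjoint sets
$S_1,S_2$ of size $k$, and put $S=S_1\cup S_2$,
$u=(\one_{S_1}-\one_{S_2})/\sqrt{2k}$, $u'=\one_S/\sqrt{2k}$. In both cases $T$ has
$f=(\kappa_\pm\beta^2+o(1))d$ edges, and in operator norm
$$\pm T/\sqrt d=\beta uu^{\mathsf T}-\beta u'u'^{\mathsf T}+o(1).$$

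Choose the location of $T$ uniformly at random. As $R\one=\one/x$, the average
off-diagonal entry of $R$ is $O(1/N)$. So the bounded variable $g=\ip u{Ru}$ has
mean $N^{-1}\tr R+O(k/N)$. The mean number of edges of $G_0$ inside $S$ is
$O(pk^2)=o(d)$. For the sign $-$, the conditional covariance of $u$ given $S$ has
norm $O(1/k)$, so $\ip{u'}{Ru}^2$ has mean $O(1/k)$. We can therefore fix a location
for which $g\ge1/\theta-2\delta$, $\ip{u'}{Ru}=o(1)$, and $G_0$ has $o(d)$ edges
inside $S$. The vector $\varphi=Ru$ has bounded norm and satisfies
$$\ip\varphi{(\pm X_0\pm T/\sqrt d-x)\varphi}=-g+\beta g^2+o(1)\ge c.$$
Consequently
\begin{equation}\label{planted}
\lambda_{\max}\big(\pm(X_0+T/\sqrt d)\big)\ge x+c .
\end{equation}

\emph{Step 2: the switchings.} Let $F$ be the set of edges of $T$ missing from $G_0$.
We treat the pairs $i<i'$ of $F$ in lexicographic order. Choose distinct vertices
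$j,j'\notin S$ such that $ij$ and $i'j'$ are edges of the current graph, $jj'$ is
not, and each of $j,j'$ has been chosen fewer than $K=\lceil32\beta^2\rceil$ times
before. Then replace $ij,i'j'$ by $ii',jj'$. The graph remains simple and
$d$-regular.

There are at least $d^2/2$ choices at each step. Indeed, $i$ and $i'$ each have at
least $d-2k$ current neighbors outside $S$, all of which are neighbors in $G_0$. At
most $2f/K\le d/8$ vertices have been chosen $K$ times. The number of ordered pairs
of neighbors of $i$ and $i'$ in $G_0$ which are adjacent in $G_0$ is at most
$pd^2+\|X_0\|d^{3/2}=o(d^2)$. Finally, only $O(d)$ pairs are equal or joined by a
new edge.

The final adjacency matrix differs from $A_0+T$ by three terms. The edges common to
$T$ and $G_0$ have Hilbert--Schmidt norm $o(\sqrt d)$. The deleted edges form a
bipartite graph with degrees at most $k$ on one side and $K$ on the other, hence of
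norm at most $\sqrt{kK}$. The edges $jj'$ form a graph of degree at most $K$. By
\eqref{planted}, the final graph satisfies $\lambda_{\max}(\pm X)\ge x$.

\emph{Step 3: counting.} Give the weight $(d^2/2)^{-|F|}$ to each sequence of
choices. Every good graph emits a total weight at least one. Conversely, $G_0$ and
the choices can be recovered from the final graph, the location, the set $F$, and
the $|F|$ oriented edges $jj'$ of the final graph. So each graph receives a weight
at most
$$N^{2k}\sum_F\big(2dN/d^2\big)^{|F|}=N^{2k}(1+2N/d)^f
=\exp\big((\kappa_\pm\beta^2+o(1))s_N\big),$$
by \eqref{speed}. Hence
$\Pp(\lambda_{\max}(\pm X)\ge x)\ge\exp(-(\kappa_\pm\beta^2+o(1))s_N)$. We conclude
by letting $\beta\downarrow\theta$.
\end{proof}

\section{The spherical integral over delocalized vectors}\label{secsph}

Set $\tau_*=d^{1/6}N^{-1/2}$. We show that delocalized vectors see no outlier other
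than the one predicted by \cite{BBP}, even after a spike is added. As in
\cite{GH,AGH}, we compare the value of a spherical integral on the bad event with
its mean. Restricting the domain of integration is an idea of \cite{CDG}. We also
integrate over the radius, with a weight which makes the annealed free energy vanish.

\begin{proposition}\label{deloc}
Let $\beta>1$ and $\eps>0$. There are $c>0$ and a neighborhood $\mathcal U$ of
$\sigma$ such that the following holds for $N$ large. Let $|S|\le Nd^{-1/6}$ and
$D=S^c$, and let $y\in\R^D$ be determined by $S$, with $|y|\le1$. Fix a sign, and let
$\mathcal B$ be the event that $\hat\mu_X\in\mathcal U$ and that some $w\in\R^D$
with $|w|\le1$ and $\|w\|_\infty\le\tau_*$ satisfies
$$\pm\ip w{Xw}+\beta\ip yw^2\ge\Big(\beta+\frac1\beta\Big)|w|^2+\eps.$$
Then $\Pp(\mathcal B)\le e^{-cN}$.
\end{proposition}

\begin{proof}
We may assume that $\eps$ is small, and choose $\gamma>\beta$ such that
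$\gamma+1/\gamma\le\beta+1/\beta+\eps/2$ and $\gamma\eps\le2$. Let $Y$ be the
$D\times D$ block of $\pm X$, and $M=Y+\beta yy^{\mathsf T}$. Let $\nu$ be the
centered Gaussian law on $\R^D$ with covariance $\mathrm{Id}/N$, and define
$$I_N=\int\one_{\{\|e\|_\infty\le2\tau_*,\ |e|\le2\}}
\exp\Big(\frac N{2\gamma}\ip e{Me}-\frac N{4\gamma^2}|e|^4\Big)\,d\nu(e).$$

\emph{The annealed bound.} Fix $e$ in the domain of integration and work under $\bP$,
conditionally on the edges meeting $S$. The event $\Reg$ then prescribes the degree
sequence inside $D$. The coefficient of $A_{ij}-p$ in the exponent is
$z_{ij}=\pm Ne_ie_j/(\gamma\sqrt d)=O(d^{-1/6})$. Hence
$$\sum_{i<j}\Lambda(z_{ij})\le(1+o(1))\frac p2\sum_{i<j}z_{ij}^2
\le\frac N{4\gamma^2}|e|^4+o(N).$$
Under the law tilted by these coefficients, the edges inside $D$ are independent,
with probabilities $(1+o(1))p$. By Lemmas \ref{local} and \ref{transfer}, the tilted
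probability of the prescribed degree sequence is at most $e^{o(N)}\bP(\Reg)$.
Therefore
\begin{equation}\label{annealed}
\E I_N=\frac{\bE[I_N\one_\Reg]}{\bP(\Reg)}
\le e^{o(N)}\sup_{|y|\le1}\int e^{N\beta\ip ye^2/2\gamma}\,d\nu(e)
=e^{o(N)}\Big(1-\frac\beta\gamma\Big)^{-1/2}.
\end{equation}

\emph{The quenched bound.} Fix a graph in $\mathcal B$ and a corresponding vector
$w$. Let $\phi(t)=\gamma/(\gamma+1/\gamma-t)$ on $[-2,2]$, extended to a continuous
function which is constant on each side of this interval. The classical formulas
$$\int\frac{d\sigma(t)}{\gamma+1/\gamma-t}=\frac1\gamma,\qquad
\int\log(\gamma+1/\gamma-t)\,d\sigma(t)=\log\gamma+\frac1{2\gamma^2}$$
give $\int\phi\,d\sigma=1$, $\int t\phi\,d\sigma=1/\gamma$ and
$\int\log\phi\,d\sigma=-1/(2\gamma^2)$. Put $\Sigma=\phi(Y)$ and let $\delta>0$. We
have $|S|=o(N)$ and $\tr Y^2\le N$. By interlacing and uniform integrability, we can
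choose $\mathcal U$ so that
$$\frac1N\tr\Sigma,\qquad\frac1N\tr(Y\Sigma),\qquad\frac1N\log\det\Sigma$$
are within $\delta$ of these three integrals.

Let $g$ be a centered Gaussian vector with covariance $\Sigma/N$. Consider the event
$\mathcal G$ that $\|g\|_\infty\le\tau_*$ and that the six quantities
$$|g|^2,\quad\ip g{Yg},\quad\ip g{\Sigma^{-1}g},\quad\ip wg,\quad\ip yg,\quad\ip{Yw}g$$
are within $\delta$ of their means. The matrices $\Sigma^{\pm1}$ are bounded and
$\|Y\|\le2\sqrt d$. By the Gaussian tail bound and Bernstein's inequality for
Gaussian quadratic forms, one of these six conditions fails with probability at most
$Ce^{-cN/d}$. \v Sid\'ak's inequality \cite{Si} states that the probability of
$\{\|g\|_\infty\le\tau_*\}$ is at least the product of the marginal probabilities,
hence at least $\exp(-4Ne^{-cd^{1/3}})$. Since $N/d\to\infty$ and
$de^{-cd^{1/3}}\to0$, the event $\mathcal G$ has probability $e^{-o(N)}$.

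Let $a^2=\gamma\eps/2\le1$, and let $\nu'$ be the law of $e=aw+g$. On $\mathcal G$,
the vector $e$ lies in the domain of integration. Up to errors $O(\delta)$, we have
$$|e|^2=1+a^2|w|^2,\qquad\ip e{Me}=a^2\ip w{Mw}+\frac1\gamma,$$
$$\frac1N\log\frac{d\nu'}{d\nu}(e)
=\frac{|e|^2-\ip g{\Sigma^{-1}g}}2-\frac{\log\det\Sigma}{2N}
=\frac{a^2|w|^2}2+\frac1{4\gamma^2}.$$
We change measure from $\nu$ to $\nu'$. The terms which do not involve $a$ cancel, and
\begin{align*}
\frac1N\log I_N&\ge\frac{a^2}{2\gamma}\Big(\ip w{Mw}-\Big(\gamma+\frac1\gamma\Big)|w|^2\Big)
-\frac{a^4|w|^4}{4\gamma^2}-C\delta-o(1)\\
&\ge\frac{\eps^2}{16}-C\delta-o(1).
\end{align*}
For $\delta$ small, $I_N\ge e^{N\eps^2/20}$ on $\mathcal B$. Markov's inequality and
\eqref{annealed} complete the proof.
\end{proof}

\section{The intermediate scales}\label{secscales}

In this section we prove Proposition \ref{reduction}. Treating the coordinates scale
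by scale goes back to Kahn and Szemer\'edi \cite{FKS}. To retain the sharp constant,
we introduce a potential which is almost monotone along the scales.

\subsection{A potential}
Fix $\beta>1$, $\eps\in(0,1)$ and a sign. Put $Y=\pm X$ and $x=\beta+1/\beta$. Let
$$\tau_k=d^{-1/3-k/12},\qquad m_k=\tau_k^{-2}=d^{2/3+k/6}.$$
Let $r$ be the first index such that $\tau_r\le\tau_*$. Then $r\ge1$ and
$Nd^{-1/3}\le m_r<Nd^{-1/6}$. Let $q$ be the last index $k\ge1$ such that
$m_k\le Nd^{-4}$, with $q=0$ if there is none. Then $1\le r-q\le24$.

Given a unit vector $v$, let $S_k=\{i:|v_i|>\tau_k\}$. Summing a geometric series for
each $i$, we get
\begin{equation}\label{sizes}
|S_k|\le m_k,\qquad\sum_{k\ge0}\tau_k^2|S_k|\le2 .
\end{equation}
Keeping these sets fixed, we round the coordinates of $v$ towards zero to multiples
of $d^{-2}N^{-1/2}$, and we still call the result $v$. This moves $v$ by at most
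$d^{-2}$. As $\|X\|\le2\sqrt d$ and $|\Gamma_\beta^\pm|\le Cd$, both sides of the
inequality to be proved change by $O(1/d)$.

Write $v^k=v_{S_k}$, and define
\begin{gather*}
\K_k=\big\{w\in\R^{S_k^c}:\ \|w\|_\infty\le\tau_k,\ |w|^2\le1-|v^k|^2\big\},\qquad
H_k(y)=\max_{w\in\K_k}\big\{2\ip wy-\beta|w|^2\big\},\\
\Psi_k=\ip{v^k}{Yv^k}-x|v^k|^2+H_k(Yv^k).
\end{gather*}
Since $H_0(y)\le|y_{S_0^c}|^2/\beta$, the definition of $\Gamma^\pm_\beta$ gives
\begin{equation}\label{top}
\Psi_0\le|v^0|^2(\Gamma^\pm_\beta-\beta).
\end{equation}
The set $\K_k$ is convex. If $w_*$ is the maximizer in $H_k(y)$, strong concavity gives
\begin{equation}\label{concave}
2\ip wy-\beta|w|^2\le H_k(y)-\beta|w-w_*|^2\qquad\text{for all }w\in\K_k.
\end{equation}

For $k\ge1$, put $u=v^k-v^{k-1}$, $y=Yv^{k-1}$ and $Z=(Yu)_{S_k^c}$. Note that
$\|u\|_\infty\le\tau_{k-1}$. We have $u+\K_k\subset\K_{k-1}$, so
$H_{k-1}(y)\ge2\ip uy-\beta|u|^2+H_k(y)$. It follows that
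\begin{equation}\label{incr}
\Psi_k-\Psi_{k-1}\le\ip u{Yu}+H_k(y+Z)-H_k(y)-\frac{|u|^2}\beta .
\end{equation}
This inequality holds for any symmetric matrix in place of $Y$.

\subsection{The scales $k\le q$}
These scales are handled by vertex expansion. Let $\ex(S)$ be the number of edges
inside $S$, plus the number of edges joining $S$ to an outside vertex which has at
least two neighbors in $S$.

\begin{lemma}\label{expansion}
Overwhelmingly, $\ex(S)\le12|S|+2d^{13/12}$ for all $S$ such that $|S|\le Nd^{-4}$.
\end{lemma}

\begin{proof}
Fix $S$ of size $m\le Nd^{-4}$. Under $\bP$, reveal the edges at the vertices of $S$
one vertex after the other, stopping if a degree exceeds $d$. Call a new edge a
repetition if its other end lies in $S$ or is adjacent to an earlier vertex. At most
$(d+1)m^2$ pairs are candidates, so the number of repetitions is dominated by a
binomial variable of mean at most $2d^2m^2/N$. It exceeds $t=6m+d^{13/12}$ with
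probability at most
$$\Big(\frac{2e\,d^2m^2}{Nt}\Big)^t\le\Big(\frac{d^2m}N\Big)^t\le\Big(\frac mN\Big)^{t/2}.$$
If all degrees in $S$ equal $d$, then $\ex(S)$ is at most twice the number of
repetitions. Lemma \ref{transfer} and a union bound over $S$ cost a factor
$d^m(eN/m)^m\le(N/m)^{2m}$. The failure probability is thus at most
$\sum_m(m/N)^{m+d^{13/12}/2}$. The terms with $m\le\sqrt N$ contribute at most
$N^{-d^{13/12}/4}$. The other terms exist only when $d\le N^{1/8}$, and contribute
at most $2^{1-\sqrt N}$. Both bounds are smaller than $e^{-Ks_N}$ for every $K$.
\end{proof}

\begin{lemma}\label{sparse}
On the event of Lemma \ref{expansion}, $\Psi_q\le\Psi_0+o(1)$ uniformly in $v$.
\end{lemma}

\begin{proof}
Assume $q\ge1$. For $k\le q$, we have $|(X-A/\sqrt d)v^k|=O(d^{-3/2})$, and $H_k$ is
$2$-Lipschitz. At the price of an error $o(1)$ in $\Psi_0$ and $\Psi_q$, we may
therefore replace $Y$ by $\pm A/\sqrt d$ throughout.

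Fix $1\le k\le q$. Let $P$ be the set of vertices outside $S_k$ which have exactly
one neighbor in $S_k$, this neighbor being outside $S_{k-1}$. Then $y_P=0$. Since
the degrees equal $d$, we also have $|Z_P|\le|u|$. For $w\in\K_k$, the vector
$w_{P^c}$ is again in $\K_k$, so
$$2\ip w{y+Z}-\beta|w|^2\le H_k(y)+\frac{|u|^2}\beta+2\ip{w_{P^c}}Z.$$
Only edges counted in $\ex(S_k)$ contribute to $\ip u{Yu}+2\ip{w_{P^c}}Z$, and each
contributes at most $2\tau_{k-1}^2/\sqrt d$. By \eqref{incr} and \eqref{sizes},
$$\Psi_q-\Psi_0\le\frac2{\sqrt d}\sum_{k=1}^q\tau_{k-1}^2\big(12|S_k|+2d^{13/12}\big)
\le48\,d^{-1/3}+8\,d^{-1/12}.\qedhere$$
\end{proof}

\subsection{The scales $q<k\le r$}
For these $k$ we have $N/m_k\le d^4$. The number of possible triples
$(S_{k-1},S_k,v^k)$ is therefore at most
\begin{equation}\label{entropy}
\Big(\frac{2eN}{m_k}\Big)^{m_k}\Big(Cd^2\sqrt{N/m_k}\Big)^{m_k}\le d^{Cm_k},
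\end{equation}
where the second factor counts lattice points in a ball.

We use the following inequality of Klein and Rio \cite[Theorem 1.1]{KR}. Let $T$ be
the supremum of a countable family of linear forms in independent centered
variables. If each form has variance at most $V$, and each of its terms is bounded
by $b$, then
\begin{equation}\label{KR}
\bP(T\ge\bE T+t)\le\exp\Big(-\frac{t^2}{2V+4b\,\bE T+3bt}\Big),\qquad t>0.
\end{equation}

\begin{lemma}\label{dense}
Let $\eta\in(0,1)$. Overwhelmingly, $\Psi_k\le\Psi_{k-1}+10\eta$ for all $v$ and all
$q<k\le r$.
\end{lemma}

\begin{proof}
Fix $k$ and a triple $(S_{k-1},S_k,v^k)$. The maximizer $w_*$ in $H_k(y)$ is
determined by $S_{k-1}$. Let
$$T=\sup\big\{\ip zZ:\ |z|\le1,\ \|z\|_\infty\le2\tau_k/\eta\big\}.$$
For $w\in\K_k$, we have $\ip{w-w_*}Z\le\max(\eta,|w-w_*|)\,T$. Thus \eqref{concave} gives
$$H_k(y+Z)-H_k(y)\le2\ip{w_*}Z+\frac{T^2}\beta+2\eta T.$$
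By \eqref{incr}, the conclusion holds for this triple as soon as
\begin{equation}\label{three}
\ip u{Yu}\le\eta,\qquad\ip{w_*}Z\le\eta,\qquad T\le|u|+\eta.
\end{equation}

Work under $\bP$, conditionally on the edges meeting $S_{k-1}$. The linear forms in
\eqref{three} involve none of these edges. They have variance at most $2/N$, and
their terms are bounded by
$2\tau_{k-1}^2/(\eta\sqrt d)=2/(\eta d^{1/3}m_k)$. Moreover
$\bE T\le(\bE|Z|^2)^{1/2}\le|u|$. By \eqref{KR}, the conditions \eqref{three} fail
with probability at most $3e^{-cb_k}$, where $b_k=\min(N,d^{1/3}m_k)$.

These conditions are determined by $S_k$. Lemma \ref{transfer} and \eqref{entropy}
bound the failure probability under $\Pp$, for all triples together, by
$3d^{Cm_k}e^{-cb_k}$. Since $m_k\le Nd^{-1/6}$, we have $m_k\log d=o(b_k)$. We also
have $s_N=o(b_k)$. This follows from \eqref{speed}, together with
$d^{1/3}m_k\ge d^{7/6}$ when $d\ge N^{1/10}$, and $m_k>Nd^{-4}\ge N^{3/5}$ otherwise.
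A union bound over at most $24$ values of $k$ ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
The vector $w=v-v^r$ belongs to $\K_r$. Let $w_*$ be the maximizer in $H_r(Yv^r)$,
and set $\hat w=w_*/|w_*|$, with $\hat w=0$ if $w_*=0$. By \eqref{concave},
$$2\ip w{Yv^r}\le H_r(Yv^r)+\beta\big(2\ip w{w_*}-|w_*|^2\big)
\le H_r(Yv^r)+\beta\ip{\hat w}w^2.$$
Hence
$$\ip v{Yv}-x|v|^2\le\Psi_r+\Big(\ip w{Yw}+\beta\ip{\hat w}w^2-x|w|^2\Big).$$
For a fixed pair $(S_r,v^r)$, the vector $\hat w$ is determined by $S_r$, and
$\|w\|_\infty\le\tau_*$. By \eqref{entropy}, there are $e^{o(N)}$ such pairs.
Proposition \ref{deloc} and Lemma \ref{esd} show that the last bracket is at most
$\eps/2$ for all $v$, outside an event of probability $e^{-cN}$. By \eqref{speed},
this holds overwhelmingly. Lemma \ref{sparse} and Lemma \ref{dense} with
$\eta=\eps/1000$ give $\Psi_r\le\Psi_0+\eps/4$ overwhelmingly. We conclude with
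\eqref{top}.
\end{proof}

\section{The annealed bound for localized vectors}\label{secloc}

On localized vectors the tilts are large, and as in \cite{AGH} the variance is
replaced by the optimal sub-Gaussian constant. The Kearns--Saul inequality
\cite{KS,BK} reads $\Lambda(z)\le(1-2p)z^2/(4\log\frac{1-p}p)$ for all $z\in\R$. For
negative $z$, we use instead $\Lambda(z)\le p(e^z-1-z)$. For $p$ small, we obtain
\begin{equation}\label{subG}
\Lambda(z)\le\frac{z^2}{4\ell}\quad(z\ge0),\qquad\Lambda(z)\le\frac{pz^2}2\quad(z\le0).
\end{equation}
This asymmetry explains why the two edges of the spectrum have different rates.

For a unit vector $u$ with positive and negative parts $u_+,u_-$, let
$\alpha(u)=\max(|u_+|^2,|u_-|^2)\in[1/2,1]$. We first bound the contribution of one
vertex outside the support of $u$.

\begin{lemma}\label{column}
Let $\eta\in(0,1)$, let the $\xi_i$ be independent Bernoulli variables of parameter
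$p$, and let $W=\sum_{i\ne i'}u_iu_{i'}(\xi_i-p)(\xi_{i'}-p)$. Uniformly over unit
vectors $u$ and $0\le t\le(1-\eta)\ell/\alpha(u)$, we have $\bE e^{tW}\le1+o(p)$.
\end{lemma}

\begin{proof}
We have $\bE W=0$, $\bE W^2\le2p^2$ and $t\le2\ell$. Moreover,
$$e^{tW}\le1+tW+t^2W^2p^{-\eta/2}+e^{tW}\one_{\{tW>\eta\ell/2\}}.$$
It suffices to show that the last term has mean $o(p)$. Write $\alpha=\alpha(u)$ and
$U=\sum_iu_i(\xi_i-p)$, so that
$$W=U^2-\sum_iu_i^2(\xi_i-p)^2\le U^2.$$

By \eqref{subG}, $\log\bE e^{zU}\le z^2(\alpha/4\ell+p/2)$ for all $z\in\R$. Hence,
for $p$ small, $\bP(U^2\ge z)\le2e^{-(1-\eta/2)\ell z/\alpha}$ for all $z\ge0$. With
$K=4/\eta$, integrating this tail gives $\bE[e^{tW};U^2\ge K]\le Cp^2$.

Let $\delta>0$ be a small constant and $I=\{i:|u_i|>\delta\}$, so that
$|I|\le\delta^{-2}$. Let $U'$ be the part of $U$ indexed by $i\notin I$. For
$z=\pm\ell/2\delta$, we have $\log\bE e^{zU'}\le pz^2e^{|z|\delta}=o(1)$. So
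$\bP(|U'|\ge\sqrt\delta)\le4p^{1/(2\sqrt\delta)}$. As $e^{tW}\le p^{-2K}$ when
$U^2<K$, the event $\{U^2<K,\ |U'|\ge\sqrt\delta\}$ contributes $O(p^2)$ if $\delta$
is small.

Finally, suppose that $U^2<K$ and $|U'|<\sqrt\delta$. Let $J=\{i\in I:\xi_i=1\}$. For
$p$ small, $|U-\sum_{i\in J}u_i|\le2\sqrt\delta$. We discard the products of opposite
signs and apply the Cauchy--Schwarz inequality to each sign separately:
$$W\le\sum_{i\ne i'\in J}u_iu_{i'}+C\sqrt\delta+2p\le\alpha\,(|J|-1)_++C\sqrt\delta+2p,$$
where $C$ depends only on $K$. For $\delta$ small, this gives
$tW\le(1-\eta)\ell\,(|J|-1)_++\eta\ell/2$. So $tW>\eta\ell/2$ requires $|J|\ge2$, and
this last event contributes at most
$$\sum_{j\ge2}\binom{|I|}jp^{\,j-(1-\eta)(j-1)-\eta/2}\le Cp^{1+\eta/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{localized}]
Fix $S$ with $|S|\le d^{2/3}$ and a unit vector $u\in\R^S$. For $j\notin S$, let
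$W_j$ be the variable of Lemma \ref{column} with $\xi_i=A_{ij}$. For a regular graph,
the last inequality in \eqref{basic} gives
$$|(Xu)_{S^c}|^2-1\le\frac1d\sum_{j\notin S}W_j.$$
This is the point where the absence of high degrees improves the speed. Let
$$F^\pm(u)=\pm\ip u{Xu}+\frac1{\beta d}\sum_{j\notin S}W_j .$$
Under $\bP$, the variables $\ip u{Xu}$ and $W_j$, $j\notin S$, are independent.
Write $\alpha=\alpha(u)$ and take $0<\kappa\le(1-\eta)\beta/\alpha$. Lemma
\ref{column} with $t=\kappa\ell/\beta$, and then \eqref{subG}, give
\begin{align*}
\log\bE e^{\kappa s_NF^\pm(u)}&\le\sum_{i<j}\Lambda\big(\pm2\kappa\ell\sqrt d\,u_iu_j\big)+o(d)\\
&\le\kappa^2s_N\sum_{i<j,\ \pm u_iu_j>0}u_i^2u_j^2+o(s_N).
\end{align*}
The last sum is at most $1/2$ for the sign $+$, and equals $\alpha(1-\alpha)$ for the
sign $-$. We choose $\kappa=(1-\eta)\beta$ in the first case and
$\kappa=(1-\eta)\beta/\alpha$ in the second. Chernoff's bound yields, uniformly in
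$S$ and $u$,
\begin{align*}
\frac1{s_N}\log\bP\big(F^+(u)\ge a-o(1)\big)&\le-(1-\eta)\beta a+\frac{\beta^2}2+o(1),\\
\frac1{s_N}\log\bP\big(F^-(u)\ge\beta-o(1)\big)
&\le-(1-\eta)\beta^2\Big(\frac1\alpha-\frac{1-\alpha}\alpha\Big)+o(1)=-(1-\eta)\beta^2+o(1).
\end{align*}

Since $\|X\|\le2\sqrt d$, restricting $u$ to a $d^{-2}$-net of the unit sphere of
$\R^S$ changes $\Gamma^\pm_\beta$ by $O(1/d)$. The above events are determined by
$S$. The choice of $S$, the net and Lemma \ref{transfer} together cost a factor
$\exp(Cd^{2/3}\log N)$, which is $e^{o(s_N)}$ by \eqref{speed}. It remains to let
$\eta\to0$.
\end{proof}

\section{Localization of the eigenvector}\label{secvec}

The freedom to vary $\beta$ in Proposition \ref{reduction} determines the localized
mass exactly.

\begin{proposition}
Let $x>2$, and let $v\perp\one$ be a unit eigenvector associated with $\lambda_2$.
Conditionally on $\lambda_2\ge x\sqrt d$, the mass $\rho(v)$ converges in probability
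to $1-\theta(x)^{-2}$.
\end{proposition}

\begin{proof}
Write $\theta=\theta(x)$, and fix $\beta>1$ and $\eps>0$. By Theorem \ref{main}, the
conditioning event has probability $\exp(-(\theta^2/2+o(1))s_N)$. With conditional
probability tending to one, the conclusion of Proposition \ref{reduction} therefore
holds, and Proposition \ref{localized} gives
$$\Gamma^+_\beta\le\frac{\theta^2+\beta^2}{2\beta}+\eps.$$
Since $\ip v{Xv}\ge\theta+1/\theta$, these two inequalities imply
$$(\theta-\beta)\Big(1-\frac1{\theta\beta}-\frac{\theta+\beta}{2\beta}\,\rho(v)\Big)\le2\eps.$$
We apply this with $\beta=\theta\pm\zeta$ and $\eps=\zeta^2$, for $\zeta>0$ small,
and find $|\rho(v)-(1-\theta^{-2})|\le C\zeta$.
\end{proof}

\section{Appendix}

\subsection{Comparison with independent edges}
Let $g(\mathbf d)$ be the number of graphs on $m$ vertices with degree sequence
$\mathbf d$. Suppose that the degrees differ by at most one, that their sum is even,
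and that their mean $\lambda(m-1)$ tends to infinity and is $o(m)$. The enumeration
theorem of McKay--Wormald \cite{MW} and Liebenau--Wormald \cite{LW} states that
\begin{equation}\label{enum}
g(\mathbf d)\sim\sqrt2\,e^{1/4}\big(\lambda^\lambda(1-\lambda)^{1-\lambda}\big)^{\binom m2}
\prod_{j=1}^m\binom{m-1}{d_j}.
\end{equation}
Equivalently, under the Erd\H os--R\'enyi law of parameter $\lambda$, the sequence
$\mathbf d$ has probability asymptotic to
$\sqrt2e^{1/4}\prod_j\mathrm{Prob}(\mathrm{Bin}(m-1,\lambda)=d_j)$.

\begin{proof}[Proof of Lemma \ref{transfer}]
Let $h(k)=k!\,(e/k)^k$ and
$$\pi(n,k)=\max_{\lambda}\mathrm{Prob}(\mathrm{Bin}(n,\lambda)=k)=\frac{h(n)}{h(k)h(n-k)}.$$
By \eqref{enum}, $\bP(\Reg)\sim\sqrt2e^{1/4}\pi(N-1,d)^N$. Stirling's formula gives
$\pi(N-1,d)\sim(2\pi d)^{-1/2}$, which proves the first claim.

For the second claim, assume $S\ne\emptyset$, and put $m=N-|S|$. Let $H$ be a
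configuration of the edges meeting $S$ such that $\Pp(H)>0$. Then
$$\Pp(H)=\bP(H)\,\frac{\bP(\text{the graph induced on }S^c\text{ has degree sequence }\mathbf d)}{\bP(\Reg)},$$
where $\mathbf d$ depends on $H$, $d_j\le d$, and $\sum_j(d-d_j)\le d|S|$.

We recall why balancing a degree sequence does not decrease $g$. Suppose that
$d_a\ge d_b+2$. Fix the edges avoiding $\{a,b\}$, the status of the pair $ab$, the
common neighbors of $a$ and $b$, and the set of vertices adjacent to exactly one of
them. The number of completions is a binomial coefficient $\binom{n_a+n_b}{n_a}$,
with $n_a-n_b=d_a-d_b$. It does not decrease when one unit of degree is moved from
$a$ to $b$.

For an upper bound, we may thus assume that the $d_j$ differ by at most one. Then
$d/2\le d_j\le d$. Replacing $p$ by the edge density of $\mathbf d$ can only increase
the numerator, which by \eqref{enum} is at most
$(\sqrt2e^{1/4}+o(1))\prod_j\pi(m-1,d_j)$. Since
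$0\le\log h(k+1)-\log h(k)\le1/2k$, we have
$$\log\frac{\pi(m-1,d_j)}{\pi(N-1,d)}\le\frac{d-d_j}d+\frac{|S|}N.$$
Summing over $j$, we obtain
$\Pp(H)/\bP(H)\le(1+o(1))e^{2|S|}\pi(N-1,d)^{-|S|}\le d^{|S|}$ for $N$ large.
\end{proof}

\subsection{A local bound for the degree sequence}
\begin{proof}[Proof of Lemma \ref{local}]
Let $m$ be the number of vertices. There is $p'=(1-o(1))p$ such that the
characteristic function of every edge has modulus at most $e^{-p'(1-\cos t)}$. By
Fourier inversion, any degree sequence has probability at most
$$\frac1{(2\pi)^m}\int_{[-\pi,\pi]^m}\exp\Big(-p'\sum_{i<j}\big(1-\cos(t_i+t_j)\big)\Big)\,dt.$$
With $B=\sum_i\cos t_i$, the sum is at least $(m^2-B^2)/2-m$. Let $\delta=d^{-1/2}$.
Where $|B|\le(1-\delta)m$, the integrand is at most $e^{-cN\sqrt d}$, which is
negligible. Elsewhere, $(m^2-B^2)/2\ge(1-\delta/2)m(m-|B|)$. The two signs of $B$
then contribute at most
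$$2e^{p'm}\Big(\frac1{2\pi}\int_{-\pi}^\pi e^{-(1-\delta/2)p'm(1-\cos t)}\,dt\Big)^m
=(2\pi d)^{-m/2}e^{o(N)},$$
by Laplace's method. Finally, $(N-m)\log d=o(N)$.
\end{proof}

\subsection{Concentration of the spectral measure}
\begin{proof}[Proof of Lemma \ref{esd}]
Under $\bP$, the entries of $X$ are bounded by $d^{-1/2}$ and have variance
$(1+o(1))/N$, so Wigner's theorem gives $\bE\hat\mu_X\to\sigma$. If $f$ is convex and
$1$-Lipschitz, then $N^{-1}\tr f(X)$ is a convex function of the edge variables,
with Lipschitz constant $(2/Nd)^{1/2}$. By Talagrand's inequality, as in \cite{GZ},
it deviates from its mean by more than a fixed $\delta>0$ with probability at most
$Ce^{-cNd}$. A smooth compactly supported function is a difference of two convex
Lipschitz functions, and $\mathcal U$ contains a neighborhood of $\sigma$ defined by
finitely many such test functions. Hence
$\bP(\hat\mu_X\notin\mathcal U)\le Ce^{-cNd}$. It remains to divide by
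$\bP(\Reg)\ge e^{-N\log d}$.
\end{proof}

\end{document}
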